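\documentclass{amsart}
\usepackage{amssymb,amsthm}

\newtheorem{thmA}{Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{notation}[thm]{Notation}
\theoremstyle{remark}
\newtheorem{quest}[thm]{Question}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\bw}{\mathbf{w}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Tr}{Tr}

\begin{document}

\title{Permutation stability does not pass to subgroups of finite index}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
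We construct a limit group that is stable in permutations and has, for every $n\geq 2$, a normal subgroup of index $n$ that is not. These subgroups retract onto a hyperbolic limit group that is not stable, so Bradford's conjecture that all limit groups are stable is false. The stable group is a free group with finitely many centralizers extended, and we prove that every such group is stable. The proof prescribes the cycles of finitely many words in advance and realizes them by a generic surgery that adds no points. The unstable group is a double of a free group, and the obstruction is a count of fixed points.
\end{abstract}

\maketitle

\section*{Introduction}

A finitely presented group is \emph{stable} (in permutations) if permutations of a finite set that nearly satisfy its relations are close, in the normalized Hamming metric, to permutations of the same set that satisfy them exactly. Finite groups \cite{GR}, abelian groups \cite{AP} and virtually free groups \cite{LL} are stable, and the stable amenable groups are characterized in \cite{BLT}. Infinite sofic Kazhdan groups are not stable \cite{BL}, and neither is $F_2\times\Z$ \cite{Io}.

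For sofic groups, stability is a strong form of residual finiteness, and one expects such a property to pass to subgroups of finite index. This is true of very flexible stability, where the correction may use arbitrarily many extra points \cite{Io}. For stability itself the question is open, as Lazarovich and Levit point out in the introduction of \cite{LL}.

A second problem concerns \emph{limit groups}, the finitely generated fully residually free groups. Bradford conjectured that all of them are stable \cite[Conjecture 6.5]{Br}. The known results point in that direction. Free products of free abelian groups are stable. Closed orientable surface groups are flexibly stable, that is, stable if a small proportion of points may be added \cite{LLM}. For unitary approximations, limit groups are very flexibly stable \cite{FW}.

Our main result answers both problems in the negative.

\begin{thmA}\label{t:main}
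There exist limit groups $G$ and $D$ with the following properties.
\begin{enumerate}
\item $G$ is stable.
\item $D$ is hyperbolic and is not stable.
\item For every $n\geq 2$, the group $G$ has a normal subgroup of index $n$ that retracts onto $D$ and is not stable.
\end{enumerate}
\end{thmA}

Becker and Lubotzky obtained unstable hyperbolic groups as extensions of infinite Kazhdan groups by finitely generated kernels \cite{BL}. No limit group is of that form, because a nontrivial finitely generated normal subgroup of a nonabelian limit group has finite index \cite{BH}.

The first item is a case of a general positive result. Call cyclically reduced nontrivial words $w_1,\dots,w_m$ in a free group \emph{independent} if none is a proper power and $w_i$ is not conjugate to $w_j^{\pm1}$ for $i\neq j$.

\begin{thmA}\label{t:stable}
Let $w_1,\dots,w_m$ be independent words in the free group on a finite set $S$, and let $r_1,\dots,r_m\geq1$. Then the group
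\[
\big\langle\, S,\ t_{ij}\ (1\leq i\leq m,\ 1\leq j\leq r_i)\ \big|\ [t_{ij},w_i],\ [t_{ij},t_{ij'}]\,\big\rangle
\]
is stable.
\end{thmA}

Independence cannot be dropped: with $S=\{a\}$ and $w_1=w_2=a$ one obtains $F_2\times\Z$.

The method has a parallel in foliation theory. Gusm\~ao and Meni\~no Cot\'on \cite{GM} realize arbitrary noncompact oriented surfaces as leaves by gluing two foliated blocks along a cyclic subgroup. Their gluing maps range over the centralizer of the boundary holonomy. The cycles that a stabilizer must follow are \emph{predefined}, and the remaining data are chosen generically so that nothing else interferes with those cycles. We use none of their theorems, but we borrow their picture of glued blocks and keep their terminology. A block is now an action of a vertex group, the $t_{ij}$ are the gluing maps, and a random choice plays a role loosely like that of Baire category.

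Here is a sketch of the argument. Suppose that $t_i$ almost commutes with $w_i$. By stability of $\Z^2$ we can replace this pair by a commuting pair $(\hat t_i,v_i)$. We regard the cycles of $v_i$ as predefined and try to change the action of the free group so that $w_i$ follows them. Cutting an edge of the Schreier graph breaks every cycle that crosses it. We therefore mark a few segments of cycles at random and cut only edges all of whose crossings are marked. The broken pieces are then rejoined through new points, with the exact lengths required. To pay for the new points we give up a few orbits of each pair $(\hat t_i,v_i)$, where the gluing map can be taken to be the identity.

This last freedom disappears when a gluing map has to carry one block to a different one, as happens in a subgroup of finite index. Then $w_i$ must have the same number of fixed points in both blocks. We construct two blocks and a linear combination of fixed point counts that is positive near the first block and negative near the second.

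Section~\ref{s:blocks} introduces the groups and Section~\ref{s:rigid} constructs the two incompatible blocks. Predefined cycles are realized in Section~\ref{s:cycles}, and both theorems are proved in Section~\ref{s:proofs}.

\section{Blocks and gluings}\label{s:blocks}

\subsection{Stability}

\begin{notation}
Permutations act on the right. We write $d(\sigma,\sigma')$ for the \emph{number} of points at which $\sigma$ and $\sigma'$ differ, and $\supp\sigma$ for the set of points moved by $\sigma$. If $\sigma\in\Sym(X)$ and $Z\subset X$, then $\sigma_Z\in\Sym(Z)$ is the first return map of $\sigma$ to $Z$. The free group on $S$ is $F(S)$, and $[g,h]=ghg^{-1}h^{-1}$.
\end{notation}

\begin{defn}
A finitely presented group $\langle S\mid R\rangle$ is \emph{stable} if for every $\eps>0$ there is $\delta>0$ with the following property. Let $X$ have $N$ points and let $\alpha:F(S)\to\Sym(X)$ be a homomorphism with $|\supp\alpha(r)|\leq\delta N$ for all $r\in R$. Then there is a homomorphism $\alpha':F(S)\to\Sym(X)$ that is trivial on $R$ and satisfies $d(\alpha(s),\alpha'(s))\leq\eps N$ for all $s\in S$.
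\end{defn}

The definition does not depend on the finite presentation \cite{AP}. We shall often use that a product of $n$ conjugates of elements of $R^{\pm1}$ moves at most $n\max_{r\in R}|\supp\alpha(r)|$ points.

\begin{thm}[Arzhantseva--P\u aunescu \cite{AP}]\label{t:AP}
The group $\Z^d$ is stable for every $d\geq 1$.
\end{thm}

The next lemma is standard.

\begin{lemma}\label{l:retract}
A finitely presented retract $D$ of a stable group $H$ is stable.
\end{lemma}
\begin{proof}
Write $D=\langle S\mid R\rangle$ and choose a finite presentation of $H$ whose generators contain $S$. The retraction sends each further generator to a word in $S$. Given $\alpha:F(S)\to\Sym(X)$, let each further generator act as that word. After this substitution, every relator of $H$ is a fixed product of conjugates of elements of $R^{\pm1}$. So if $\alpha$ nearly satisfies $R$, its extension nearly satisfies the relators of $H$. Correct the extension to an action of $H$ and restrict to $D$.
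\end{proof}

\subsection{Extensions of centralizers and doubles}

Let $F=F(S)$ and let $\bw=(w_1,\dots,w_m)$ be independent words. Let $\bar F$ be a second copy of $F$, identified with it by $f\mapsto\bar f$. Define
\begin{align*}
G(\bw)&=\langle\, F,\ t_1,\dots,t_m\mid [t_i,w_i]=1\,\rangle,\\
D(\bw)&=\langle\, F,\ \bar F,\ z_1,\dots,z_m\mid z_1=1,\ z_iw_iz_i^{-1}=\bar w_i\,\rangle .
\end{align*}
The first is the group of Theorem~\ref{t:stable} with all $r_i=1$. The second is the fundamental group of a graph of groups with two vertices joined by $m$ edges. An action of $D(\bw)$ consists of two actions of $F$, which we call its \emph{blocks}, and of gluing maps that conjugate the two images of each $w_i$.

The class of limit groups contains the finitely generated free groups and is closed under taking finitely generated subgroups. It is also closed under passing from $\Gamma$ to $\Gamma*_C(C\times\Z)$, where $C$ is the centralizer of a nontrivial element (see \cite{CG}).

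\begin{prop}\label{p:groups}
The groups $G(\bw)$ and $D(\bw)$ are limit groups, and $D(\bw)$ is hyperbolic. For $n\geq2$, let $H_n$ be the kernel of the homomorphism $G(\bw)\to\Z/n$ that kills $F$ and sends each $t_i$ to $1$. Then $H_n$ retracts onto a subgroup isomorphic to $D(\bw)$.
\end{prop}
\begin{proof}
By independence, $w_i$ fixes only the vertex $F$ in the Bass--Serre tree of $G(w_1,\dots,w_{i-1})$. Its centralizer in that group thus lies in $F$ and equals $\langle w_i\rangle$. By induction, $G(\bw)$ is a limit group.

Write $D=D(\bw)$. Form $D^n\rtimes\langle\sigma\rangle$, where $\sigma$ has order $n$ and $\sigma(g_1,\dots,g_n)\sigma^{-1}=(g_n,g_1,\dots,g_{n-1})$. Put
\[
\Psi(f)=(f,\bar f,\dots,\bar f)\quad(f\in F),\qquad \Psi(t_i)=(z_i^{-1},z_i,1,\dots,1)\,\sigma .
\]
The relations of $D$ show that $\Psi(t_i)$ commutes with $\Psi(w_i)$, so $\Psi$ is a homomorphism on $G(\bw)$. It maps $H_n$ into $D^n$, and its first coordinate is a homomorphism $\rho:H_n\to D$. In the other direction, the formulas
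\[
\iota(f)=f,\qquad \iota(\bar f)=t_1ft_1^{-1},\qquad \iota(z_i)=t_1t_i^{-1}
\]
respect the relations of $D$ and define $\iota:D\to H_n$. Since $\Psi(t_1)=\sigma$, the map $\rho\circ\iota$ fixes every generator. Hence $D$ is a retract of $H_n$, and in particular a limit group.

The subgroups $\langle w_i\rangle$ form a malnormal family of quasiconvex subgroups of $F$. So no nontrivial element of $D$ fixes two edges of the Bass--Serre tree, and $D$ is hyperbolic by the combination theorem \cite{BF}.
\end{proof}

\subsection{Abelian blocks}

We shall need to discard a few orbits of an abelian group, so the orbits should be small.

\begin{lemma}\label{l:split}
Let $d,q\geq 1$. An action of $\Z^d$ on $N$ points can be changed, at no more than $q^2N^{1-1/d}$ points for each standard generator, into an action whose orbits have at most $N/q+N^{1-1/d}$ points.
\end{lemma}
\begin{proof}
Fewer than $q$ orbits have more than $N/q$ points. Let $\Z^d/K$ be one of them, with $n$ points. The lattice dual to $K$ has covolume $1/n$. By Minkowski's theorem it contains a primitive element $\mu$ with $|\mu(e_j)|\leq n^{-1/d}$ for all standard generators $e_j$. Thus $\mu(K)=\Z$ and $\mu(\Z^d)=\frac1\nu\Z$ for an integer $\nu$. Some $\mu(e_j)$ is nonzero, so $1/\nu\leq n^{-1/d}$.

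The function $\mu$ descends to $C=\Z^d/(K\cap\ker\mu)$. For $c<c'$ in $\frac1\nu\Z$, the slab $\{z\in C: c\leq\mu(z)<c'\}$ is a fundamental domain for translation by any vector on which $\mu$ equals $c'-c$. The slab therefore carries an action of $\Z^d$, in which $e_j$ acts by translation whenever the translate stays in the slab.

Our orbit is the slab with $[c,c')=[0,1)$, so each level set of $\mu$ in $C$ has $n/\nu$ points. Hence at most $|\mu(e_j)|\,n\leq n^{1-1/d}$ points leave any given slab under $e_j$. Divide $[0,1)$ into at most $q$ intervals of length at most $1/q+1/\nu$ with endpoints in $\frac1\nu\Z$. Replacing the orbit by the corresponding slabs proves the lemma.
\end{proof}

\section{Rigid blocks}\label{s:rigid}

Let $\Lambda$ be the kernel of $\SL_3(\Z)\to\SL_3(\Z/3)$. It is torsion-free and finitely presented, and it has property (T) (see \cite{BHV}). For a prime $p\neq3$ it maps onto $\SL_3(\Z/p)$, so it acts $2$-transitively on the projective plane over $\Z/p$. Fix a finite presentation $\Lambda=\langle A\mid R_0\rangle$ with nontrivial relators.

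\subsection{The cost of removing points}

Becker and Lubotzky \cite{BL} showed that a large $2$-transitive action of a Kazhdan group is not close to any action on one point fewer. We need a linear version of this: each removed point forces a definite number of errors. To get it we iterate an averaging operator in an approximate action, as Kun does in \cite{Kun}. Set
\[
\Delta=\frac1{4|A|}\sum_{a\in A}(2-a-a^{-1}).
\]

\begin{thm}[Ozawa \cite{Oz}]\label{t:Ozawa}
Since $\Lambda$ has property {\rm(T)}, there are $\kappa\in(0,1)$ and finitely many $\xi_i\in\R[\Lambda]$ such that $\Delta^2-\kappa\Delta=\sum_i\xi_i^*\xi_i$ in $\R[\Lambda]$.
\end{thm}

\begin{lemma}\label{l:linear}
There are constants $\eps_0,C_0>0$ with the following property. Let $\Lambda$ act $2$-transitively on a set $X$ with $N$ points, and let $Z\subset X$ satisfy $|X\setminus Z|\leq\eps_0N$. Let $\gamma:F(A)\to\Sym(Z)$ be a homomorphism such that, for each $a\in A$, at most $\eps_0N$ points $z\in Z$ have $z\gamma(a)\neq za$. Then
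\[
|X\setminus Z|\leq C_0\sum_{r\in R_0}|\supp\gamma(r)| .
\]
\end{lemma}
\begin{proof}
Let $\chi$ denote the sum on the right. We may assume $Z\neq X$, so that $\eps_0N\geq1$. Let $V$ and $V'$ be the spaces of complex functions with sum zero on $X$ and on $Z$. They carry unitary representations $\pi$ of $\Lambda$ and $\pi'$ of $F(A)$, and $\pi$ is irreducible by $2$-transitivity.

Give $\operatorname{Hom}(V',V)$ the unnormalized Hilbert--Schmidt norm $\|\cdot\|_2$, and let $F(A)$ act on it by $g\cdot T=\pi(g)T\pi'(g)^{-1}$. As an operator on this space, $\Delta$ satisfies $0\leq\Delta\leq1$. Put
\[
\cE(T)=\langle\Delta\cdot T,T\rangle=\frac1{4|A|}\sum_{a\in A}\|a\cdot T-T\|_2^2 .
\]

Lift the $\xi_i$ to $\R[F(A)]$ once and for all. Then $\Delta^2-\kappa\Delta-\sum\xi_i^*\xi_i$ is a fixed linear combination of differences $g-h$, where $g$ and $h$ have the same image in $\Lambda$. For such a pair,
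\[
g\cdot T-h\cdot T=\pi(g)\,T\,\big(\pi'(g)^{-1}-\pi'(h)^{-1}\big)
\]
has rank at most $d(\gamma(g),\gamma(h))$, which is at most a fixed multiple of $\chi$. Hence there is a constant $C_1$ such that every $T$ of operator norm at most $1$ satisfies
\begin{equation}\label{e:sos}
\|\Delta\cdot T\|_2^2\geq\kappa\,\cE(T)-C_1\chi .
\end{equation}

Let $T_0:V'\to V$ be extension by zero. The operator $a\cdot T_0-T_0$ has rank at most $\eps_0N$ and norm at most $2$, so $\cE(T_0)\leq\eps_0N$. Define $T_{n+1}=(1-\Delta)\cdot T_n$. Since $1-\Delta$ is a convex combination of group elements, every $T_n$ has operator norm at most $1$. By \eqref{e:sos},
\[
\cE(T_n)-\cE(T_{n+1})=\langle\Delta^2(2-\Delta)\cdot T_n,T_n\rangle\geq\|\Delta\cdot T_n\|_2^2\geq\kappa\,\cE(T_n)-C_1\chi .
\]
Thus $\cE(T_{n+1})\leq(1-\kappa/2)\cE(T_n)$ as long as $\cE(T_n)>2C_1\chi/\kappa$. Moreover $\|T_{n+1}-T_n\|_2^2\leq\cE(T_n)$. Let $T$ be the first $T_n$ with $\cE(T_n)\leq2C_1\chi/\kappa$, or the limit of the $T_n$ if there is none. In both cases
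\[
\cE(T)\leq2C_1\chi/\kappa,\qquad \|T-T_0\|_2\leq C_2\sqrt{\eps_0N},
\]
where $C_2$ depends only on $\kappa$. Since $\|T_0\|_2^2=|Z|-1\geq(1-2\eps_0)N$, we can fix $\eps_0$ so small that $\|T\|_2^2\geq N/2$.

Let $K=TT^*$ and $\lambda=\Tr K/\dim V\geq1/2$. We have $\pi(a)K\pi(a)^{-1}=(a\cdot T)(a\cdot T)^*$, whence
\[
\|\pi(a)K\pi(a)^{-1}-K\|_2\leq2\|a\cdot T-T\|_2 .
\]
Conjugation by $\pi$ is a representation of $\Lambda$ whose invariant vectors are the scalars. By Theorem~\ref{t:Ozawa}, $\Delta\geq\kappa$ on their orthogonal complement. Therefore
\[
\|K-\lambda I\|_2^2\leq4\cE(T)/\kappa\leq8C_1\chi/\kappa^2 .
\]
The kernel of $K$ has dimension at least $\dim V-\dim V'=|X\setminus Z|$, so the left side is at least $|X\setminus Z|/4$. Take $C_0=32C_1/\kappa^2$.
\end{proof}

\subsection{Words that tell two blocks apart}

\begin{notation}\label{n:rigid}
Let $B$ be a disjoint copy of $A$ and let $F=F(A\cup B)$. Let $\theta$ be the involution of $F$ that exchanges each $a\in A$ with its copy. Let $R$ consist of $R_0$, the commutators $[a^{\pm1},b]$ with $a\in A$ and $b\in B$, and the images of all these words under $\theta$. Thus $\theta R=R$ and $\langle A\cup B\mid R\rangle=\Lambda\times\Lambda$.

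Let $X$ be a $2$-transitive $\Lambda$-set with $N\geq2$ points. Let $\alpha:F\to\Sym(X)$ be the action in which $A$ acts through $\Lambda$ and $B$ acts trivially. Fix $x_0\in X$ and put $X^-=X\setminus\{x_0\}$. A homomorphism $\gamma:F\to\Sym(X^-)$ is \emph{$\eps$-near} $\alpha$ if, for each $s\in A\cup B$, at most $\eps N$ points $x\in X^-$ have $x\gamma(s)\neq x\alpha(s)$. Some generator moves $x_0$, so this forces $\eps N\geq1$.

Given such a $\gamma$ and a subset $U\subset X^-$, set
\[
U_0=\bigcup_{r\in R}\supp\gamma(r),\qquad
\partial U=\{x\in X^-\setminus U: x\gamma(a)\in U\text{ for some }a\in A^{\pm1}\}.
\]
\end{notation}

\begin{cor}\label{c:expansion}
There is a constant $C\geq1$ such that, if $\gamma$ is $\frac{\eps_0}2$-near $\alpha$ and $|U|\leq\frac{\eps_0}2N$, then
\[
|U|+1\leq C\big(|\partial U|+|U_0\setminus U|\big).
\]
\end{cor}
\begin{proof}
Let $Z=X^-\setminus U$ and define $\gamma':F(A)\to\Sym(Z)$ by $\gamma'(a)=\gamma(a)_Z$. The hypotheses of Lemma~\ref{l:linear} hold for $\gamma'$, and $|X\setminus Z|=|U|+1$. On $Z\setminus\partial U$, the maps $\gamma'(a)^{\pm1}$ and $\gamma(a)^{\pm1}$ agree. So, for $r\in R_0$, the maps $\gamma'(r)$ and $\gamma(r)$ agree at all but $|r|\,|\partial U|$ points of $Z$. Hence $|\supp\gamma'(r)|\leq|U_0\setminus U|+|r|\,|\partial U|$, and Lemma~\ref{l:linear} gives the claim.
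\end{proof}

Fix an integer $\ell$ with $(1+1/C)^\ell>2(2C+1)$. List the elements $g^{-1}rg$, where $r\in R$ and $g\in F(A)$ has length at most $\ell$, as $c_1,\dots,c_n$. For $I\subset\{1,\dots,n\}$, let $u_I$ be the product of the $c_i$ with $i\in I$, in increasing order. These are the random subproducts of computational group theory \cite{BCFLS}. For an action $\gamma$ of $F$ on a finite set, define
\[
\Phi(\gamma)=\frac1{2^n}\sum_I\Big(|\supp\gamma(u_I)|-|\supp\gamma(\theta u_I)|\Big).
\]
Note that $\Phi(\gamma\circ\theta)=-\Phi(\gamma)$, and that the words $u_I$ do not depend on $X$.

\begin{prop}\label{p:sign}
There is $\eps_1>0$, independent of $X$, such that $\Phi(\gamma)>0$ whenever $\gamma:F\to\Sym(X^-)$ is $\eps_1$-near $\alpha$.
\end{prop}
\begin{proof}
Define $U_{j+1}=U_j\cup\partial U_j$ for $j\geq 0$, and let $U_B=\bigcup_{b\in B}\supp\gamma(b)$. Since $\alpha$ is trivial on $R\cup B$, the sizes of $U_\ell$ and $U_B$ are at most a fixed multiple of $\eps_1N$. Choose $\eps_1\leq\eps_0/2$ so that both are at most $\eps_0N/2$. Corollary~\ref{c:expansion} with $U=\emptyset$ shows that $U_0\neq\emptyset$.

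We first bound the supports of the $\gamma(\theta u_I)$ from above. If $x\in\partial U_B$, then $x$ is fixed by $\gamma(B)$, while $x\gamma(a)$ is moved by $\gamma(b)$ for some $a\in A^{\pm1}$ and $b\in B$. So $\gamma([a,b])$ moves $x$. Thus $\partial U_B\subset U_0$, and Corollary~\ref{c:expansion} gives $|U_B|\leq2C|U_0|$. Each $\theta u_I$ lies in the subgroup generated by $B\cup R$, so its support is contained in $U_B\cup U_0$. Hence
\[
|\supp\gamma(\theta u_I)|\leq(2C+1)|U_0|\quad\text{for all }I.
\]

Next we bound the supports of the $\gamma(u_I)$ from below. For $j<\ell$, Corollary~\ref{c:expansion} gives $|U_j|\leq C|\partial U_j|$, because $U_0\subset U_j$. Therefore
\[
|U_\ell|\geq(1+1/C)^\ell|U_0|>2(2C+1)|U_0| .
\]
The set $U_\ell$ is the union of the supports of the $\gamma(c_i)$. Given $x\in U_\ell$, let $i$ be the least index such that $\gamma(c_i)$ moves $x$. If $i\notin I$, then $\gamma(u_I)$ and $\gamma(u_{I\cup\{i\}})$ send $x$ to different points, so at least one of them moves $x$. The average of $|\supp\gamma(u_I)|$ is thus at least $|U_\ell|/2>(2C+1)|U_0|$.
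\end{proof}

\section{Generic cuts and predefined cycles}\label{s:cycles}

In this section $F=F(S)$, the words $w_1,\dots,w_m$ are any independent family, and $k=\sum|w_i|$. Our goal is the following statement.

\begin{prop}\label{p:predefined}
For every $\tau\in(0,1)$ there is $\eta>0$ with the following property. Let $X$ have $N$ points, and suppose that we are given
\begin{itemize}
\item a homomorphism $\alpha:F\to\Sym(X)$;
\item permutations $v_i$ of $X$ with $d(v_i,\alpha(w_i))\leq\eta N$, and $v_i$-invariant subsets $X_i\subset X$;
\item a set $Y\subset X$ disjoint from $X_i\alpha(u)$ for every $i$ and every prefix $u$ of $w_i$ with $0\leq|u|<|w_i|$.
\end{itemize}
Then there are a set $X'$, obtained by adding at most $\tau N$ new points to $X\setminus Y$, a homomorphism $\alpha':F\to\Sym(X')$, and injections $f_i:X_i\to X'$ such that:
\begin{enumerate}
\item $f_i(xv_i)=f_i(x)\alpha'(w_i)$ for all $x\in X_i$;
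\item $f_i(x)=x$ for all but at most $\tau N$ points $x\in X_i$;
\item for each $s\in S$, all but at most $\tau N+2|Y|$ points $x\in X$ lie in $X\setminus Y$ and satisfy $x\alpha'(s)=x\alpha(s)$.
\end{enumerate}
\end{prop}

The cycles of $v_i$ in $X_i$ are the \emph{predefined cycles}. Item (1) says that every one of them becomes a cycle of $\alpha'(w_i)$, with no error.

\subsection{Steps}

A \emph{position} is a pair $p=(i,j)$ with $0\leq j<|w_i|$. Its letter $s(p)\in S^{\pm1}$ is the $(j+1)$-st letter of $w_i$, and its successor is $p^+=(i,j+1\bmod|w_i|)$. Let $\cP$ be the set of the $k$ positions.

Reading cyclically from $p$ gives the infinite \emph{forward word} $s(p)s(p^+)\cdots$. Reading the inverses of the preceding letters gives the infinite \emph{backward word} of $p$. These $2k$ words are reduced, and they are the infinite powers of the cyclic permutations of the $w_i^{\pm1}$. By independence, and because no nontrivial element of $F$ is conjugate to its inverse, they are pairwise distinct. Fix $h\geq1$ such that their prefixes of length $h$ are pairwise distinct.

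Let $\cG$ be the Schreier graph of $\alpha$. It has an edge labelled $s$ from $x$ to $x\alpha(s)$ for each $x\in X$ and $s\in S$. A \emph{step} is an element $\omega=(x,p)$ of $\Omega=X\times\cP$, and we write $x(\omega)=x$ and $s(\omega)=s(p)$. The step $\omega$ \emph{crosses} the edge of $\cG$ that is traversed when $s(p)$ is read from $x$. Each edge is crossed by at most $k$ steps.

Define a permutation $\psi$ of $\Omega$ as follows. If $p$ is not the last position of a word, then $\psi(x,p)=(x\alpha(s(p)),p^+)$. If $p$ is the last position of $w_i$, write $w_i=u\,s(p)$ and set $\psi(x,p)=(x\alpha(u)^{-1}v_i,\,p^+)$. Thus
\begin{equation}\label{e:return}
\psi^{|w_i|}(x,(i,0))=(xv_i,(i,0)).
\end{equation}
A step $\omega$ is \emph{false} if $x(\psi\omega)\neq x(\omega)\alpha(s(\omega))$. There are at most $m\eta N\leq\eta|\Omega|$ false steps. Below, a \emph{cycle} is a cycle of $\psi$, and an \emph{interval} is a sequence of consecutive steps of a cycle.

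\subsection{Generic cuts}

\begin{lemma}\label{l:cuts}
If $\eta$ is small enough in terms of $\tau$ and the words, there are a set $E$ of edges of $\cG$ and a set $\Omega^*\subset\Omega$ such that:
\begin{enumerate}
\item[(a)] $|E|\leq|\Omega^*|\leq\tau N$;
\item[(b)] $\Omega^*$ contains every false step and every step that crosses an edge of $E$;
\item[(c)] in a cycle that is not contained in $\Omega^*$, each maximal interval of $\Omega^*$ has at least $2h+2$ steps, and its first and last steps are not false and cross edges of $E$.
\end{enumerate}
\end{lemma}
\begin{proof}
Put $n=|\Omega|=kN$ and $\beta=\tau/(15k)$. Choose integers $M$ and $L$, and then $\eta$, so that
\[
M\geq\frac{2k(2h+2)}{\beta^{k+1}},\qquad L\geq\frac{8k^2M}{\beta^{2k+1}},\qquad \eta\leq\min\Big\{\frac{\beta^{k+1}}{2k},\frac{\beta}{6L}\Big\}.
\]
Call each cycle of length less than $M$ a \emph{short segment}. Partition every other cycle into intervals with lengths in $[M,2M)$, called \emph{long segments}. Separately, partition every cycle of length at least $L$ into intervals with lengths in $[L,2L)$, called \emph{windows}.

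\smallskip\noindent\emph{Part 1: The random marking.}
Mark each segment independently with probability $\beta$. A step $\omega$ is a \emph{candidate} if all the steps that cross the same edge as $\omega$ lie in marked segments. This event depends on at most $k$ segments, so it has probability at least $\beta^k$. It is independent of the corresponding event for all but at most $2k^2M$ steps, since a segment has fewer than $2M$ steps and an edge is crossed by at most $k$.

The number of candidates in a window $W$ therefore has mean at least $\beta^k|W|$ and variance at most $2k^2M|W|$. Call $W$ \emph{poor} if it has fewer than $\beta^k|W|/2$ candidates. By Chebyshev's inequality this has probability at most $8k^2M/(\beta^{2k}L)\leq\beta$. So we can fix a marking for which the lengths of the marked segments and of the poor windows add up to at most $2\beta n$.

\smallskip\noindent\emph{Part 2: Pruning.}
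Start with the set of edges crossed by candidates, and delete from it the edges crossed by false steps. Then repeat the following operation for as long as possible. If a long segment has at least one but fewer than $2h+2$ steps crossing edges of the current set, delete those edges from the set. Let $E$ be the final set, and call the steps that cross its edges \emph{cuts}. Cuts are candidates and are not false. A long segment has either no cut or at least $2h+2$ cuts.

Each long segment is used for at most one operation, and there are at most $n/M$ of them. So the number of candidates that are not cuts is at most
\[
k\Big(\eta n+\frac{(2h+2)n}{M}\Big)\leq\beta^{k+1}n .
\]
A window $W$ with no cut is either poor or contains at least $\beta^k|W|/2$ such candidates. Hence the windows with no cut have total length at most $4\beta n$.

\smallskip\noindent\emph{Part 3: The set $\Omega^*$.}
A \emph{gap} is a maximal interval without cuts, or a whole cycle without cuts. Let $\Omega^*$ be the union of
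\begin{enumerate}
\item[(i)] the short segments that contain a cut;
\item[(ii)] for each long segment that contains a cut, its subinterval from the first cut to the last;
\item[(iii)] the gaps that contain a false step.
\end{enumerate}
Then (b) holds, and $\Omega^*$ consists of all the cuts together with some entire gaps.

Suppose that a cycle meets $\Omega^*$ and is not contained in it. Then it has cuts and is partitioned into long segments. A maximal interval of $\Omega^*$ in this cycle begins and ends with a cut, so it contains an interval of type (ii). This proves (c).

The sets of types (i) and (ii) lie in marked segments, so they contribute at most $2\beta n$ steps. The gaps of type (iii) and length at most $6L$ contribute at most $6L\eta n\leq\beta n$. In a gap longer than $6L$, all but at most $4L$ steps lie in windows contained in the gap, and these windows have no cut. Such gaps thus contribute at most $3\cdot4\beta n$. Altogether $|\Omega^*|\leq15\beta n=\tau N$. Finally $|E|\leq|\Omega^*|$, because every edge of $E$ is crossed by a cut.
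\end{proof}

\subsection{Predefined cycles}

We now rejoin the broken cycles. We use folded graphs and their completion to coverings \cite{St}. That independent words can be given cycles of independently chosen lengths is the phenomenon behind Wise's omnipotence theorem \cite{Wi}.

\begin{proof}[Proof of Proposition~\ref{p:predefined}]
Take $\eta$, $E$ and $\Omega^*$ from Lemma~\ref{l:cuts}. Let $\Omega^\circ$ be the union of the cycles that meet some $X_i\times\{(i,0)\}$. By \eqref{e:return} and the invariance of $X_i$, its steps are the pairs $(x\alpha(u),(i,|u|))$, where $x\in X_i$ and $u$ is a prefix of $w_i$ with $|u|<|w_i|$. Hence $x(\omega)\notin Y$ for all $\omega\in\Omega^\circ$.

Let $\cG_0$ be obtained from $\cG$ by removing the edges of $E$, the vertices of $Y$ and the edges incident to $Y$. By (b), each step $\omega\in\Omega^\circ\setminus\Omega^*$ crosses an edge of $\cG_0$ that leads from $x(\omega)$ to $x(\psi\omega)$. We add new edges for the other steps of $\Omega^\circ$.
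\begin{itemize}
\item For each cycle contained in $\Omega^\circ\cap\Omega^*$, add a disjoint circle that spells its letters.
\item In the other cycles of $\Omega^\circ$, call the maximal intervals of $\Omega^*$ \emph{arcs}. For each arc $\omega_0,\dots,\omega_{l-1}$, put $\omega_l=\psi\omega_{l-1}$ and add a new path from $x(\omega_0)$ to $x(\omega_l)$ that spells $s(\omega_0)\cdots s(\omega_{l-1})$.
\end{itemize}
By (c), $l\geq2h+2$. Also by (c), no edge of $\cG_0$ reads $s(\omega_0)$ from $x(\omega_0)$, and none reads $s(\omega_{l-1})^{-1}$ from $x(\omega_l)$.

Consider the ends of new paths at a vertex $x$ of $\cG_0$. Read from $x$, the first $h$ letters of such an end form a prefix of the forward word of $p$ if $\omega_0=(x,p)$, or of the backward word of $p$ if $\omega_l=(x,p)$. An arc is determined by $\omega_0$, and also by $\omega_l$. So different ends at $x$ spell different words of length $h$. Identify their common initial parts. This produces a tree of depth $h$ at $x$ with one leaf for each end.

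The resulting graph $\cG'$ is folded: at each vertex, every letter of $S^{\pm1}$ can be read along at most one edge. At the vertices of $\cG_0$ this follows from the two preceding paragraphs. At the new vertices it holds because all the words are reduced and the trees have distinct leaves. Call a vertex \emph{private} if it lies on a new circle or is the vertex reached after $h+1$ edges along a new path. Private vertices take part in no identification.

Let $X'$ be the vertex set of $\cG'$. It has at most $|\Omega^*|\leq\tau N$ new points. The edges labelled $s$ define a partial injection of $X'$, which we extend to a permutation $\alpha'(s)$. Item (3) holds because $\cG'$ contains $\cG_0$.

Define $f:\Omega^\circ\to X'$ as follows. If $\omega\notin\Omega^*$, put $f(\omega)=x(\omega)$. Otherwise, let $f(\omega)$ be the vertex of the new path or circle from which the letter of $\omega$ is read. By construction,
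\begin{equation}\label{e:equivariant}
f(\psi\omega)=f(\omega)\,\alpha'(s(\omega))\qquad\text{for all }\omega\in\Omega^\circ .
\end{equation}
Put $f_i(x)=f(x,(i,0))$. Item (1) follows from \eqref{e:return} and \eqref{e:equivariant}, and item (2) follows from (a).

It remains to see that $f_i$ is injective. Suppose that $\omega,\omega'\in\Omega^\circ$ have the same position and that $f(\omega)=f(\omega')$. By \eqref{e:equivariant}, $f(\psi^j\omega)=f(\psi^j\omega')$ for all $j\geq0$. If the cycle of $\omega$ or of $\omega'$ meets $\Omega^*$, one of these vertices is private. A private vertex has only one preimage under $f$, so $\omega=\omega'$. If neither cycle meets $\Omega^*$, then $x(\omega)=x(\omega')$, and again $\omega=\omega'$.
\end{proof}

\section{Realizing the examples}\label{s:proofs}

\begin{proof}[Proof of Theorem~\ref{t:stable}]
Let $\eps>0$ and $k=\sum|w_i|$. Fix an integer $q\geq\max\{2,(3k+5)/\eps\}$ and put $\tau=q^{-k}$. Let $\eta\leq\tau$ be given by Proposition~\ref{p:predefined}.

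Let $\alpha$ assign permutations of a set $X$ with $N$ points to the generators, so that every relator moves at most $\delta N$ points. If $\delta N<1$, then $\alpha$ is already an action. By decreasing $\delta$ we may therefore assume that $N$ exceeds any given constant.

For $\delta$ small and $N$ large, Theorem~\ref{t:AP} and Lemma~\ref{l:split} provide, for each $i$, commuting permutations $v_i,\hat t_{i1},\dots,\hat t_{ir_i}$ of $X$ with
\[
d(v_i,\alpha(w_i))\leq\eta N,\qquad d(\hat t_{ij},\alpha(t_{ij}))\leq\eta N,
\]
which generate a group whose orbits have at most $2N/q$ points. Collect these orbits one at a time into \emph{parcels}, closing a parcel as soon as it has at least $N/q$ points. For each $i$ we obtain a partition of $X$ into at most $q$ invariant parcels, each with at most $3N/q$ points.

To a point $y\in X$ attach the following list. For each $i$ and each prefix $u$ of $w_i$ with $0\leq |u|<|w_i|$, record the parcel of the $i$-th partition that contains $y\alpha(u)^{-1}$. There are at most $q^k$ possible lists. So some set $Y$ of $\lceil\tau N\rceil\leq2\tau N$ points has a common list. Let $X_i$ be the complement of the union of the parcels of the $i$-th partition that occur in this list. Then $X_i$ is invariant under $v_i$ and the $\hat t_{ij}$, it omits at most $3kN/q$ points, and $Y$ is disjoint from each $X_i\alpha(u)$.

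Proposition~\ref{p:predefined} now gives $X'$, $\alpha'$ and the $f_i$. Since $X'$ has at most $\tau N\leq|Y|$ new points, we may identify them with points of $Y$. Then $X'\subset X$, and we extend $\alpha'$ by the trivial action on $X\setminus X'$. Define the gluing maps by
\[
f_i(x)\,\alpha'(t_{ij})=f_i(x\hat t_{ij})\quad(x\in X_i),
\]
and let $\alpha'(t_{ij})$ be the identity outside $f_i(X_i)$. The set $f_i(X_i)$ is invariant under $\alpha'(w_i)$, which acts there as a copy of $v_i$. Hence all the relations hold.

For $s\in S$ we have $d(\alpha(s),\alpha'(s))\leq5\tau N\leq\eps N$. The maps $\alpha'(t_{ij})$ and $\hat t_{ij}$ agree at each $x\in X_i$ such that $f_i$ fixes both $x$ and $x\hat t_{ij}$. Therefore
\[
d(\alpha(t_{ij}),\alpha'(t_{ij}))\leq\eta N+3kN/q+2\tau N\leq\eps N .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:main}]
We return to the free group $F=F(A\cup B)$ and the words $u_I$ of Section~\ref{s:rigid}. Take the roots of the nontrivial elements among the $u_I$ and $\theta u_I$, and keep one cyclically reduced representative of each class under conjugation and inversion. This gives independent words $\bw=(w_1,\dots,w_m)$ such that every $u_I$ and every $\theta u_I$ is conjugate to a power of some $w_i$. The $u_I$ and $\theta u_I$ are trivial in $\Lambda\times\Lambda$, which is torsion-free. So the $w_i$ are trivial there too.

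Put $G=G(\bw)$ and $D=D(\bw)$. By Proposition~\ref{p:groups} these are limit groups and $D$ is hyperbolic. By Theorem~\ref{t:stable}, $G$ is stable.

We show that $D$ is not stable. Let $X$ be the projective plane over $\Z/p$, for a large prime $p$, and let $N$, $\alpha$ and $X^-$ be as in Notation~\ref{n:rigid}. Define $\alpha_0:F\to\Sym(X^-)$ by $\alpha_0(s)=\alpha(s)_{X^-}$ for $s\in A\cup B$. If $\alpha(w)=1$, then $\alpha_0(w)$ moves at most $|w|$ points. This applies to each $w_i$ and each $\theta w_i$.

Let $F$ act on $X^-$ by $\alpha_0$, let $\bar F$ act by $\alpha_0\circ\theta$, and let every $z_i$ act trivially. Then each relator of $D$ moves at most $2\max_i|w_i|$ points, a number that does not depend on $p$.

Suppose that $D$ is stable. For $p$ large there is then an action of $D$ on $X^-$ whose blocks $\gamma,\bar\gamma:F\to\Sym(X^-)$ differ from $\alpha_0$ and $\alpha_0\circ\theta$, respectively, at no more than $\eps_1N-1$ points on each generator. So both $\gamma$ and $\bar\gamma\circ\theta$ are $\eps_1$-near $\alpha$. Proposition~\ref{p:sign} gives
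\[
\Phi(\gamma)>0,\qquad \Phi(\bar\gamma)=-\Phi(\bar\gamma\circ\theta)<0 .
\]
But the gluing maps conjugate $\gamma(w_i)$ to $\bar\gamma(w_i)$ for every $i$. Hence $\gamma(u)$ and $\bar\gamma(u)$ move the same number of points whenever $u$ is one of the $u_I$ or $\theta u_I$. Thus $\Phi(\gamma)=\Phi(\bar\gamma)$, a contradiction.

Finally, the normal subgroup $H_n$ of Proposition~\ref{p:groups} has index $n$ in $G$ and retracts onto $D$. By Lemma~\ref{l:retract} it is not stable.
\end{proof}

\section{Open questions}

The approximate actions of $D$ used above become exact once the missing point is put back. So they do not contradict the following weakening of Bradford's conjecture.

\begin{quest}
Is every limit group flexibly stable?
\end{quest}

Theorem~\ref{t:stable} treats centralizers of elements of the original free group. Every limit group embeds in a group obtained by iterating this construction, where each stage may extend the centralizer of any nontrivial element of the previous one (see \cite{CG}). Extending our proof would require a version of Proposition~\ref{p:predefined} for such groups in place of $F$.

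\begin{quest}
Is every iterated extension of centralizers of a free group stable?
\end{quest}

Our stable group contains $\Z^2$. This is used in an essential way, since it is what lets a gluing map be the identity on the cycles we give up.

\begin{quest}
Does some stable hyperbolic group have a subgroup of finite index that is not stable?
\end{quest}

\end{document}
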